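\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lema}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{fact}[teo]{Fact}
\theoremstyle{definition}
\newtheorem{deff}[teo]{Definition}
\newcommand{\cat}{\operatorname{cat}}
\newcommand{\cupl}{\operatorname{cup}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\PSp}{\mathrm{PSp}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\MU}{\mathit{MU}}
\newcommand{\MP}{\mathit{MP}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
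\newcommand{\lin}[1]{\langle #1\rangle}
\begin{document}
\begin{center}ON THE ASYMPTOTIC LS-CATEGORY OF COMPACT GROUPS\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}\footnotesize
ABSTRACT. We prove that, for every $n$, the LS-category of the $r$-th power of the rotation group $\SO(n)$ is $r$ times the mod $2$ cup-length of $\SO(n)$, up to an error $o(r)$. We also compute this growth rate for the spinor groups and for all compact simple Lie groups of types $A$ and $C$, and we deduce the corresponding result for definably compact groups in o-minimal structures. The proofs rest on a comparison theorem valid for every finite complex $X$: the growth rate of $\cat(X^r)$ can be computed in complex cobordism.
\end{quote}

\section{Introduction}

This paper deals with the Lusternik--Schnirelmann category of compact groups, both classical and o-minimal. We normalize it so that $\cat(X)=0$ for contractible $X$. In \cite{Ba}, E.~Baro defines its analogue $\cat(X)^{\mathcal R}$ for sets definable in an o-minimal expansion $\mathcal R$ of a real closed field. For a definably connected definably compact group $G$ he proves that $\cat(G)^{\mathcal R}=\cat(\mathbb L(G))$, where $\mathbb L(G)=G/G^{00}$ is the associated compact Lie group. What remains is to compute the right-hand side, which is part of the first problem on Ganea's list \cite{Ga}.

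The answer is known for $\SU(n)$ \cite{Si}, for its quotients when $n$ is a prime power \cite{IMN}, and in some cases of low rank. For $n\leq 10$ the category of $\SO(n)$ equals its mod $2$ cup-length \cite{IMN,IKM}, and N.~Iwase, K.~Kikuchi and T.~Miyauchi suggest in \cite{IKM} that this might hold for all $n$. Writing $\cupl$ for the mod $2$ cup-length and $\nu_2$ for the $2$-adic valuation, we have
$$\cupl(\SO(n))=\sum_{j=1}^{n-1}2^{\nu_2(j)}=\tfrac12\, n\log_2 n+O(n).$$
In contrast, the published upper bounds that we know for general $n$ are quadratic in $n$, for $\SO(n)$ as well as for $\Spin(n)$ and $\Sp(n)$ (see \cite{MP} for the latter).

Here we compute the category per factor of a large power. Since $\cat$ is subadditive on products, every connected finite complex $X$ has an \emph{asymptotic LS-category}
$$\cat_\infty(X)=\lim_{r\to\infty}\frac{\cat(X^r)}{r},\qquad \cupl(X)\leq\cat_\infty(X)\leq \cat(X).$$
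It is also the growth rate of the sequential topological complexity of $X$, because $\cat(X^{r-1})\leq \mathrm{TC}_r(X)\leq\cat(X^r)$ \cite{BGRT}. Our main result shows that the cup-length formula is exact for $\cat_\infty$, in every rank.

\begin{teo}\label{main}
Let $G$ be a finite product of tori and of groups $\SO(n)$, $\Spin(n)$, $\SU(n)$, $\Sp(n)$, $\PSp(n)$. Then
$$\cat(G^r)=r\cdot\cupl(G)+o(r).$$
In particular, $\cat_\infty(\SO(n))=\sum_{j=1}^{n-1}2^{\nu_2(j)}$ for all $n$.
\end{teo}

The next result completes the list of simple groups of types $A$, $B$ and $C$.

\begin{teo}\label{typeA}
Let $C$ be a nontrivial central subgroup of $\SU(n)$, and let $q$ be the largest prime power which divides $n$ and is not coprime to $|C|$. Then $\cat_\infty(\SU(n)/C)=n+2q-3$.
\end{teo}

In the o-minimal setting we obtain the following.

\begin{cor}\label{omin}
Let $G$ be a definably connected definably compact group in a sufficiently saturated $\mathcal R$. If the commutator subgroup of $\mathbb L(G)$ is as in Theorem \ref{main}, then $\cat(G^r)^{\mathcal R}=r\cdot\cupl(\mathbb L(G))+o(r)$.
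\end{cor}

The lower bounds in these statements are standard, and the work lies in the upper bounds. In Section \ref{s:gen} we attach to each spectrum $M$ a lower bound $\cat_M(X)$ for $\cat(X)$, and we prove that the one given by complex cobordism is asymptotically sharp.

\begin{teo}\label{comp}
For every connected finite complex $X$ we have $\cat_\infty(X)\leq\cat_{\MU}(X)$. Consequently, $\cat_\infty(X)=\lim_r\cat_{\MU}(X^r)/r$.
\end{teo}

We also show there that the equations in complex cobordism needed for an upper bound only have to be solved over valuation rings. Section \ref{s:val} solves them for $\SO(n)$, by means of the trace form on the $2$-torsion points of a formal group. The results on groups are deduced in Section \ref{s:gr}.

We point out that we do not compute $\cat(G)$ itself. The error term cannot be dropped in general, since $\cat(\Spin(9))=8$ by \cite{IK} while $\cupl(\Spin(9))=6$. That $\cat_\infty$ can be smaller than $\cat$ was already known (see \cite{FKS}). The exceptional groups and the remaining groups of type $D$ are not treated.

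Several of our tools adapt ideas of others. Stable forms of the category go back to Y.~Rudyak \cite{Ru}. Lemma \ref{split} is a fibrewise form of the stable splitting of polyhedral products \cite{BBCG}. Lemma \ref{descent} is modelled on the descent theorem for $h$-covers of B.~Bhatt and P.~Scholze \cite[\S 11]{BS}. The classes of Section \ref{s:val} are cobordism versions of Schur's $P$-functions (compare \cite{NN}). In Section \ref{s:gr} we use Koszul objects as in \cite{ABIM}, and the fact that even classes on a Lie group have weight at least two as in \cite{IMN}.

\section{Notation and preliminaries}

Throughout, $X$ is a connected finite CW complex. A \emph{local system} on $X$ is a functor from $X$, regarded as an $\infty$-groupoid, to spaces, spectra or module spectra. Local systems of spaces correspond to fibrations over $X$. All constructions on local systems are made fibrewise, and all limits and colimits are homotopy ones. We write $\otimes$ for the smash product, $\Sph$ for the sphere spectrum and $\one$ for the constant local system $\Sph$. A \emph{thick ideal} is a class of spectra closed under cofibres, retracts and smashing with arbitrary spectra.

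A \emph{filtration} is a sequence $0=F_{-1}\to F_0\to F_1\to\cdots$. Its colimit is $F_\infty$ and its graded pieces are $\gr_kF=F_k/F_{k-1}$. Products of filtrations are filtered by total degree.

Let $\G_k=\G_k(X)$ be the $(k+1)$-fold fibrewise join of the based path fibration of $X$.

\begin{fact}\emph{\cite{Sc}, \cite[Ch.~2]{CLOT}}\label{schwarz}
We have $\cat(X)\leq k$ if and only if $\G_k$ has a section.
\end{fact}

Put $P_k=\Sigma^\infty_+\G_k$, so that $P_\infty=\one$, and let $C_k$ be the cofibre of $P_k\to\one$. The fibres of $C_k$ are $\Sigma^{k+1}(\Sigma^\infty\Omega X)^{\otimes(k+1)}$, and $\gr_kP\simeq P_0\otimes C_{k-1}$. Each map $C_{k-1}\to C_k$ is null on fibres.

For a space $Y$, let $QY$ be the fibre of $\Omega^\infty\Sigma^\infty_+Y\to\Omega^\infty\Sph$ over $1$. We have $Q(*)\simeq *$ and a natural map $Y\to QY$. A choice of base point identifies this map with $Y\to\Omega^\infty\Sigma^\infty Y$. Iterating it $j$ times gives a cube $U\mapsto Q^UY$, indexed by the subsets $U$ of $\{1,\dots,j\}$, where $Q^U$ is the $|U|$-fold iterate of $Q$. We need the following higher Freudenthal theorem.

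\begin{fact}\emph{\cite{BH}}\label{freud}
If $Y$ is $k$-connected with $k\geq1$, then the map $Y\to\lim_{U\neq\emptyset}Q^UY$ is $(k(j+1)+1)$-connected.
\end{fact}

We use the nilpotence theorem \cite{DHS} in the following form, due to M.~Hopkins and J.~Smith.

\begin{fact}\emph{\cite[\S 3]{Ma}}\label{nilp}
There is a function $g(t)=o(t)$ such that the Postnikov truncation $\tau_{\leq t}\Sph$ is a retract of a spectrum having a filtration with $g(t)$ graded pieces, each of the form $\MU\otimes Y$.
\end{fact}

We finish with the classical computations for the rotation groups. Let $n\geq3$, $m=\lfloor (n-1)/2\rfloor$ and $B=\SO(2m+2)/\mathrm U(m+1)$. The space $B$ has only even cells. Its tautological complex bundle $\xi$ of rank $m+1$ is trivial as a real bundle. The pullback of $\xi$ to $\SO(n)\subset\SO(2m+2)$ is trivial as a complex bundle.

\begin{fact}\label{classical}
Let $G$ be $\SO(n)$ or $\Spin(n)$, of rank $\ell=\lfloor n/2\rfloor$. Let $I$ be the set of odd integers in $[1,m]$ in the first case and in $[3,m]$ in the second. For $i\in I$, let $q_i$ be the least power of $2$ with $iq_i>m$.

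\emph{(a) \cite{Bor}} $H^*(G;\F_2)$ is the tensor product of the algebras $\F_2[x_i]/(x_i^{2q_i})$, $i\in I$, $\deg x_i=i$, and of an exterior algebra on $\ell-|I|$ generators of degree $>m$. Hence $\cupl(G)=\ell+2\sum_{i\in I}(q_i-1)$.

\emph{(b) \cite{Bott}} $H_*(\Omega G;\F_2)$ is the tensor product of the algebras $\F_2[b_i]/(b_i^2)$, $i\in I$, $\deg b_i=i-1$, and of a polynomial algebra on $\ell$ generators of degree $\geq m$. For odd $p$, $H_*(\Omega G;\F_p)$ is polynomial on $\ell$ generators over $\F_p[\pi_1G]$.

\emph{(c) \cite[Ch.~III, \S 6]{MT}} For $i\in I$, the integral class $c_i(\xi)$ is divisible by $2$, and $c_i(\xi)/2$ pulls back to $x_i^2$ in $H^*(G;\F_2)$.
\end{fact}

We also recall from \cite{Bott} that $\Omega G$ has only even cells for every compact connected Lie group $G$. For $\SU(n)$ and $\Sp(n)$, the ring $H_*(\Omega G;\mathbb Z)$ is polynomial on $\operatorname{rank}G$ generators.

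\section{Asymptotic LS-category of finite complexes}\label{s:gen}

In this section we prove Theorem \ref{comp} in a stronger form.

\begin{deff}
For a spectrum $M$, let $\cat_M(X)$ be the least $k\geq 0$ such that $M\otimes P_k\to M\otimes\one$ has a section. Let $\N_c(X)$ be the thick ideal generated by the spectra $M$ with $\cat_M(X)\leq c$.
\end{deff}

By Fact \ref{schwarz}, $\cat_M(X)\leq\cat_\Sph(X)\leq\cat(X)$.

Fix $c\geq 0$ and put $\kappa=\cat(X)+1$. On $X^r$ consider the external product of $r$ copies of the fibrewise cone on $\G_c$. Let $Z_j$ be its subspace of points with at most $j$ coordinates outside the base $\G_c$ of the cone. The product of the cones is obtained from $Z_j$ by attaching, in each fibre, cells of dimension $>j$. Hence the fibres of $Z_j$ are $(j-1)$-connected.

\begin{lema}\label{product}
There is a map $Z_j\to\G_{rc+j\kappa}(X^r)$ over $X^r$.
\end{lema}
\begin{proof}
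A section of $\G_{\kappa-1}$ gives a map from the cone on $\G_c$ to $\G_c*\G_{\kappa-1}=\G_{c+\kappa}$ which extends the inclusion of $\G_c$. So $Z_j$ maps to the union of the products $\G_{k_1}\times\dots\times\G_{k_r}$ with $\sum k_i\leq rc+j\kappa$.

A point of such a product consists of a point $t\in\prod\Delta^{k_i}$ together with a path $\gamma^i_a$ for each positive coordinate $t^i_a$. Triangulate $\prod\Delta^{k_i}$ by the chains of the poset $\prod\{0,\dots,k_i\}$. Let $s_\alpha$ be the barycentric coordinates of $t$ in this triangulation. The $\alpha$ with $s_\alpha>0$ form a chain, so their sums $|\alpha|$ are distinct, and $t^i_{\alpha_i}>0$ for all $i$. We send our point to the point of the join which has, in position $|\alpha|$, the path $(\gamma^1_{\alpha_1},\dots,\gamma^r_{\alpha_r})$ with weight $s_\alpha$. These maps agree on intersections.
\end{proof}

\begin{lema}\label{split}
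Suppose that $\cat_M(X)\leq c$. Then $M\otimes\Sigma^\infty_+Z_\bullet\simeq(M\otimes\one)\oplus N_\bullet$ as filtrations, where the projection onto the first summand is the augmentation and all the maps $N_j\to N_{j+1}$ are null.
\end{lema}
\begin{proof}
The filtration $\Sigma^\infty_+Z_\bullet$ is the external product of $r$ copies of $Y=(P_c\to\one=\one=\cdots)$. By hypothesis the augmentation $M\otimes Y\to M\otimes\one$ has a section. Its fibre $Y'$ satisfies $Y'_k=0$ for $k\neq0$. The product of $Y'$ with any filtration $F$ has terms $Y'_0\otimes\gr_jF$ and null transition maps. We may therefore replace the first copy of $Y$ by $\one$, at the cost of splitting off a summand with null transition maps. Now repeat with the other copies.
\end{proof}

We first remove the unstable obstructions.

\begin{prop}\label{unstable}
If $\cat_\Sph(X)\leq c$ and $r\dim X\geq2$, then
$$\cat(X^r)\leq rc+\kappa\big\lceil\sqrt{r\dim X}\,\big\rceil .$$
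In particular, $\cat_\infty(X)\leq\cat_\Sph(X)$.
\end{prop}
\begin{proof}
Let $j=\lceil\sqrt{r\dim X}\rceil\geq2$. By Lemma \ref{split}, each map $\Sigma^\infty_+Z_i\to\Sigma^\infty_+Z_{i+1}$ factors through $\one$, compatibly with the augmentations. Hence $QZ_i\to QZ_{i+1}$ factors through the terminal local system $*$. Since $Q(*)\simeq*$, the same is true of $Q^UZ_i\to Q^UZ_{i+1}$ for every nonempty $U\subset\{1,\dots,j\}$.

A section of $\lim_{U\neq\emptyset}Q^UZ_j$ is a compatible family of maps of local systems $\Delta^U\to Q^UZ_j$, where $\Delta^U$ is the constant simplex with vertex set $U$. Suppose that we have such a family with values in $Q^UZ_i$ for $|U|\leq i$; for $i=0$ this is vacuous. For $|U|=i+1$ it determines a map $\partial\Delta^U\to Q^UZ_i$. The composite with $Q^UZ_i\to Q^UZ_{i+1}$ factors through $*$, and so it extends over $\Delta^U$. This gives the family for $i+1$.

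After $j$ steps we have a section of $\lim_{U\neq\emptyset}Q^UZ_j$. By Fact \ref{freud}, the map from $Z_j$ to this limit is $j^2$-connected on fibres. As $\dim X^r\leq j^2$, the section lifts to $Z_j$. We conclude by Lemma \ref{product} and Fact \ref{schwarz}.
\end{proof}

\begin{teo}\label{thick}
If $\MU\in\N_c(X)$, then $\cat_\infty(X)\leq c$.
\end{teo}
\begin{proof}
Let $D_j$ be the cofibre of $\Sigma^\infty_+Z_j\to\one$. For a spectrum $M$, let $b(M)\leq\infty$ be the least $b$ such that $M\otimes D_j\to M\otimes D_{j+b}$ is null for all $r\geq1$ and $j\geq0$. This number does not increase when we take a retract of $M$ or smash it with a spectrum.

For a cofibre sequence $M'\to M\to M''$ we have $b(M)\leq b(M')+b(M'')$. Indeed, the map $M\otimes D_j\to M\otimes D_{j+b(M'')}$ lifts to $M'\otimes D_{j+b(M'')}$, and so it dies after $b(M')$ further steps. By Lemma \ref{split}, $b(M)\leq1$ whenever $\cat_M(X)\leq c$. It follows that $b(\MU)$ is finite.

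Let $t=r\dim X$ and $h=b(\MU)g(t)$, so that $h=o(r)$. By Fact \ref{nilp}, $b(\tau_{\leq t}\Sph)\leq h$. The canonical map $\one\to D_h$ factors through $D_0$, and therefore it lifts to $\tau_{>t}\Sph\otimes D_h$. This local system has $t$-connected fibres over a complex of dimension $t$, so the map is null. Thus $\Sigma^\infty_+Z_h\to\one$ has a section, and $\cat_\Sph(X^r)\leq rc+h\kappa$ by Lemma \ref{product}. Applying Proposition \ref{unstable} to $X^r$, we get
$$\cat_\infty(X)=\cat_\infty(X^r)/r\leq c+h\kappa/r.$$
Now let $r\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{comp}]
The first assertion is a case of Theorem \ref{thick}. Applied to $X^r$, it gives $r\cat_\infty(X)\leq\cat_{\MU}(X^r)\leq\cat(X^r)$.
\end{proof}

Next we give a way to check the hypothesis of Theorem \ref{thick}. Let $\MP=\bigvee_{i\in\mathbb Z}\Sigma^{2i}\MU$ be the $E_\infty$-ring of periodic complex cobordism. Its ring $\pi_0$ is the Lazard ring $L$, a countable polynomial ring over $\mathbb Z$. For a finite set $T$ of variables, let $\MP[T]=\MP\otimes\Sigma^\infty_+\mathbb N^T$. For a finite list $\rho$ of nonzero elements of $L[T]$, let $M(T;\rho)$ be the tensor product over $\MP[T]$ of the cofibres $\MP[T]/\rho_i$.

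Each $\MP[T]/\rho_i$ has even homotopy, so its endomorphisms as a module are detected on the bottom cell. In particular $\rho_i$ acts on it as a null map. Hence
\begin{equation}\label{null}
\text{every element of the ideal $(\rho)$ acts on $M(T;\rho)$ as a null module map.}
\end{equation}

\begin{lema}\label{descent}
Consider a finite system of linear equations over $L$ which has a solution in every valuation ring over $L$. Let $\N$ be a thick ideal which contains $M(T;\rho)$ whenever the system has a solution in $L[T]/(\rho)$. Then $\MU\in\N$.
\end{lema}
\begin{proof}
Call $(T;\rho)$ \emph{bad} if $M=M(T;\rho)$ is not in $\N$. Let $(T;\rho)$ be bad and let $a,b\in L[T]$ be nonzero.

(i) \emph{If $ab\in(\rho)$, then $(T;\rho,a)$ or $(T;\rho,b)$ is bad.} Indeed, by (\ref{null}), $M$ is a retract of $M/ab$, which is an extension of $M/a$ and $M/b$.

(ii) \emph{If $t$ is a new variable, then $(T,t;\rho,at-b)$ or $(T,t;\rho,bt-a)$ is bad.} Indeed, the corresponding modules $M'$ and $M''$ are equivalent to the cofibres of
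$$at-b\colon M[t]\to M[t]\qquad\text{and}\qquad at-b\colon t^{-1}M[t^{-1}]\to M[t^{-1}].$$
The two sources decompose $M[t^{\pm1}]$ as a direct sum, while the two targets overlap in one copy of $M$. This gives a cofibre sequence $M\to M'\oplus M''\to M'[t^{-1}]$. Its last term is the cofibre of a map between countable sums of copies of $M'$. So if $M'$ and $M''$ lie in $\N$, then so does $M$.

Suppose that $\MU\notin\N$. Then $(\emptyset;\emptyset)$ is bad, since $\MU$ is a retract of $\MP$. Using (i) and (ii) we build an increasing sequence of bad pairs. As all the rings are countable, we can arrange that each pair $a,b$ which appears at some stage is treated infinitely often. The colimit $V$ of the rings $L[T]/(\rho)$ then has no zero divisors, and of any two of its elements one divides the other. So $V$ is zero or a valuation ring. The system has a solution in $V$, and hence at some finite stage. That stage is not bad, a contradiction.
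\end{proof}

\section{Cobordism of rotation groups over valuation rings}\label{s:val}

We keep the notation $B$, $\xi$, $m$ of Fact \ref{classical}, and now write $c_i\in\MU^{2i}(B)$ for the Chern classes of $\xi$. Let $x\oplus y$ be the formal group law of $\MU$, with inverse $\bar x$. Put
$$f(x)=\frac{x-\bar x}{x}=\sum_{j\geq0}f_jx^j .$$
Then $f_0=2$, and $xf(x)$ is a unit multiple of $[2](x)=x\oplus x$.

\begin{lema}\label{classes}
There are classes $u_i\in\MU^{2i}(B)$, $i\geq1$, with $u_i=0$ for $i>m$, such that $(-1)^ic_i=\sum_{j}f_ju_{i+j}$ for all $i\geq1$.
\end{lema}
\begin{proof}
Let $\eta$ be the complexified canonical line bundle on $\mathbb RP^\infty$, with Euler class $t$. Then $\MU^*(B\times\mathbb RP^\infty)=\MU^*(B)[[t]]/(tf(t))$. Since $\bar t=t$ in this ring, the Euler class of $\xi\otimes\eta$ is a unit multiple of $\sum_i(-1)^ic_it^{m+1-i}$. As a real bundle $\xi\otimes\eta$ is isomorphic to $(m+1)\eta$, so its Euler class is also a unit multiple of $t^{m+1}$. Hence there is a homogeneous series $v(t)$ with
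$$\sum_i(-1)^ic_it^{m+1-i}\equiv tf(t)v(t)\pmod{t^{m+1}}.$$
Let $u_i$ be the coefficient of $t^{m-i}$ in $v(t)$.
\end{proof}

Note that $u_i$ reduces to $\pm c_i/2$ in integral cohomology. Define an $\MU^*$-linear map $\sigma$ on series divisible by $x$ by $\sigma(x^i)=u_i$. Similarly, define $\sigma_2$ on series divisible by $xy$ by $\sigma_2(x^iy^j)=u_iu_j$. Lemma \ref{classes} says that $\sigma(x^if)=(-1)^ic_i$.

Let $\theta(x,y)=(y-\bar x)/(x\oplus y)$, a series with constant term $1$. For $a\geq1$ put
$$h_a(x)=(x\bar x)^a\,\theta(x,\bar x),\qquad
\psi_a(x,y)=\frac{(y-x)(xy)^a\,\theta(x,y)-(y-\bar y)\,h_a(x)}{y-\bar x}.$$
The numerator vanishes for $y=\bar x$, for $x=0$ and for $y=0$. So $\psi_a$ is a power series divisible by $xy$. We have $\psi_a(x,x)=-h_a(x)$. The homogeneous part of $\psi_a$ of lowest degree in $x,y$ has degree $2a$ and is congruent to $(xy)^a$ modulo $2$.

\begin{lema}\label{quad}
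For all $a\geq1$ we have $\sigma_2(\psi_a)+\sigma(h_a)=0$ in $\MU^*(B)$.
\end{lema}
\begin{proof}
Since $\MU^*(B)$ is torsion free, we may work rationally. Take variables $y_1,\dots,y_k$ and put $R_l=\prod_{j\neq l}(y_l-\bar y_j)/(y_l-y_j)$. By partial fractions,
\begin{equation}\label{pf}
\prod_j\frac{t-\bar y_j}{t-y_j}=1+\sum_jR_j\,\frac{y_j-\bar y_j}{t-y_j}.
\end{equation}
Setting $t=\bar y_l$ gives $\sum_jR_j(y_j-\bar y_j)/(y_j-\bar y_l)=1$. Moreover, the function $(y-x)(xy)^a/(x\oplus y)$ is antisymmetric. Therefore
$$\sum_{l,j}R_lR_j\,\psi_a(y_l,y_j)=-\sum_lR_l\,h_a(y_l).$$
This is the required identity for the series $u_i'=\sum_lR_ly_l^i$ in place of $u_i$.

By (\ref{pf}), the $u'_i$ satisfy the equations of Lemma \ref{classes} for the Chern classes of the virtual bundle $\bar\zeta-\zeta$, where $\zeta$ has Chern roots $y_1,\dots,y_k$. As $f$ is rationally invertible, those equations express the $u_i$ as universal series in the Chern classes. So the identity can be written in terms of the power sums $s_1,s_2,\dots$ of the formal group logarithms of the Chern roots. For $\bar\zeta-\zeta$ the even power sums vanish, and the odd ones are independent in any given range of degrees once $k$ is large. Hence the identity holds for every bundle whose even power sums vanish. This is the case for $\xi$, because $\xi\oplus\bar\xi$ is trivial.
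\end{proof}

We can now prove the main result of this section.

\begin{teo}\label{val}
Let $V$ be a valuation ring over $L$ and let
$$H=\big(V\otimes_L\MU^*(B)\big)/(c_1,\dots,c_{m+1}).$$
If $q$ is a power of $2$ and $iq>m$, then $u_i^q=0$ in $H$.
\end{teo}
\begin{proof}
\emph{Step 1: reductions.} The module $\MU^*(B)$ is free of finite rank. So the assertion is that a certain linear system, with coefficients in a subring $L'\subset L$ on finitely many of the polynomial generators, has a solution in $V$. By the Smith normal form, this happens if and only if the matrix and the augmented matrix have the same ideals of minors in $V$. By the valuative criterion for integral dependence of ideals \cite[\S 6.8]{HS}, it is enough to treat the discrete valuation rings between $L'$ and its field of fractions. We may also complete.

Thus let $V$ be a complete discrete valuation ring of characteristic $0$. If $2$ is a unit, then $f$ is invertible and all the $u_i$ vanish in $H$. So assume that the residue characteristic is $2$. We are free to choose the images of the remaining generators of $L$. We choose them so that the formal group has finite height over the residue field. By Weierstrass preparation, $A=V[[x]]/(f)$ is then free of some finite rank $\nu$. Finally we make the faithfully flat base change to the valuation ring of an algebraic closure $K$ of the field of fractions. We keep the names $V$, $A$ and $H$.

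Let $\Gamma$ be the set of roots of $f$ in the maximal ideal of $V$. The invariant differential of the formal group shows that $[2]'(x)$ is twice a unit. Hence $xf'(x)$ is twice a unit in $A$. So the roots are simple and nonzero, and $A$ is a subring of $V^\Gamma$ which spans $K^\Gamma$.

For $g\in K^\Gamma$ put $\Tr g=\sum_{z\in\Gamma}g(z)$. We write $^\vee$ for the dual lattice with respect to the form $\Tr(gg')$. Let $\fa=xA$. Euler's formula $A^\vee=f'(x)^{-1}A$ gives
\begin{equation}\label{dual}
A^\vee=\tfrac12\fa,\qquad \fa^\vee=\tfrac12A.
\end{equation}
In particular $\Tr\fa\subset2V$. We deduce that
\begin{equation}\label{trace}
\text{if $g\in K^\Gamma$ and $g^2\in\fa$, then $\Tr g\in\sqrt2\,V$.}
\end{equation}
Indeed, such a $g$ has values in $V$, and so $(\Tr g)^2\equiv\Tr(g^2)\equiv0$ modulo $2V$.

\smallskip
\emph{Step 2: the quadratic relations.} Take variables $\epsilon_z$ for $z\in\Gamma$, and write $\lin g=\sum_zg(z)\epsilon_z$. Let $\mathcal Q=\lin\fa+\lin\fa\lin\fa$, a $V$-module of polynomials isomorphic to $\fa\oplus\mathrm{Sym}^2\fa$. Let $\mathcal K$ be the $K$-span of the $\nu$ polynomials $\epsilon_z-\epsilon_z^2$. By Lemma \ref{classes}, $\sigma$ and $\sigma_2$ induce a linear map $\mathcal Q\to H$. We show that this map kills $\mathcal K\cap\mathcal Q$.

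By Lemma \ref{quad}, it kills the elements
$$\rho_a=\sum_{z,z'}\psi_a(z,z')\epsilon_z\epsilon_{z'}+\sum_zh_a(z)\epsilon_z .$$
We have $\bar z=z$ on $\Gamma$. So for $z\neq z'$ the value $\psi_a(z,z')=(z'-z)(zz')^a/(z\oplus z')$ is antisymmetric. Hence $\rho_a=\sum_zh_a(z)(\epsilon_z-\epsilon_z^2)$ lies in $\mathcal K$.

Modulo the maximal ideal of $V$, the module $\fa$ has basis $x,\dots,x^\nu$, with $x^{\nu+1}=0$. The quadratic part of $\rho_a$ becomes $\lin{x^a}^2$ plus terms $\lin{x^j}\lin{x^k}$ with $j+k>2a$. Thus $\rho_1,\dots,\rho_\nu$ span a direct summand of $\mathcal Q$ of rank $\nu$, and this summand must be $\mathcal K\cap\mathcal Q$.

\smallskip
\emph{Step 3: squaring.} Let $a\geq1$ and $\fb=x^{2a}A$.

\smallskip
\noindent\emph{Claim. If $w\in x^aA$, then $\lin w^2\in\mathcal K+\lin\fb+\lin\fb\lin\fa$.}

\smallskip
Assume the Claim, and let $J_a$ be the ideal of $H$ generated by the $u_j$ with $j\geq a$. By Step 2, $\sigma(w)^2\in J_{2a}$ for all $w\in x^aA$. By polarization, $2\sigma(w)\sigma(w')\in J_{2a}$ for all $w,w'\in x^aA$. It follows that the square of every element of $J_a$ lies in $J_{2a}$. By iteration $u_i^q\in J_{iq}=0$, as required.

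\smallskip
\noindent\emph{Proof of the Claim.} The image of $\lin\fb+\lin\fb\lin\fa$ modulo $\mathcal K$ is finitely generated and torsion free, hence free. So it suffices to take a $K$-linear form $\lambda$ on polynomials which vanishes on $\mathcal K$ and has values in $V$ on $\lin\fb+\lin\fb\lin\fa$, and to prove that $\lambda(\lin w^2)\in V$.

Choose a basis $e_j$ of $\fa$ and nonzero $\delta_j\in V$ such that the $\delta_je_j$ form a basis of $\fb$. Let $e^*_j$ be the dual basis of $\fa^\vee$. By (\ref{dual}), $2e_j^*\in A$ and $2w^2\fb^\vee\subset\fa$. Since $e_j^*/\delta_j\in\fb^\vee$, we get
$$4w^2e_j^*e_k^*\in\delta_j\fa\cap\delta_k\fa .$$
Fix square roots of the $\delta_j$ and put
$$g_j=\frac{2we_j^*}{\sqrt{\delta_j}},\qquad \gamma_{jk}=\sqrt{\delta_j}\sqrt{\delta_k}\;\lambda\big(\lin{e_j}\lin{e_k}\big).$$
As $V$ is a valuation ring, $\sqrt{\delta_j}\sqrt{\delta_k}$ divides one of $\delta_j,\delta_k$ and is divisible by the other. Therefore $g_jg_k\in\fa$ and $\gamma_{jk}=\gamma_{kj}\in V$. By (\ref{trace}), $\Tr g_j\in\sqrt2\,V$.

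Let $g=\sum_j\sqrt{\gamma_{jj}}\,g_j$. Since $w=\sum_j\Tr(we_j^*)e_j$, we have
\begin{equation}\label{four}
4\lambda(\lin w^2)=\sum_{j,k}\gamma_{jk}\Tr g_j\Tr g_k\equiv(\Tr g)^2\pmod{4V}.
\end{equation}
Here the diagonal terms of the two sides agree, and the other terms occur in equal pairs, each of which adds up to an element of $4V$.

Now let $\mu(z)=\lambda(\epsilon_z)$. Since $\lambda(\lin\fb)\subset V$, we have $\mu\in\fb^\vee$, and so $4w^2\mu\in2\fa$. On the other hand $\mu(z)=\lambda(\epsilon_z^2)$ and $\epsilon_z=\sum_je_j^*(z)\lin{e_j}$. Hence
$$4w^2\mu=\sum_{j,k}\gamma_{jk}\,g_jg_k\equiv g^2\pmod{2\fa}.$$
Thus $(g/\sqrt2)^2\in\fa$, and (\ref{trace}) gives $\Tr g\in2V$. By (\ref{four}), $\lambda(\lin w^2)\in V$.
\end{proof}

\section{Asymptotic LS-category of compact groups}\label{s:gr}

In this section we turn relations $u^q=0$ into upper bounds. Let $G$ be a compact connected semisimple Lie group of rank $\ell$. Let $R=\MU[1/s]$ for some integer $s\geq1$, and put $\Lambda=R\otimes\Sigma^\infty_+\Omega G$.

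Local systems of $R$-modules on $G$ are the same as $\Lambda$-modules, and $R\otimes P_0$ corresponds to $\Lambda$. The ring $\Lambda_*$ is a commutative Hopf algebra, free of finite type over $R_*$ and concentrated in even degrees. We have $\Lambda_0=\mathbb Z[1/s][\pi_1G]$. We call a module \emph{induced} if it has the form $\Lambda\otimes_RY$. The tensor product of an induced module with any local system is again induced.

\begin{lema}\label{lift}
Let $F$ be a filtration of $\Lambda$-modules with induced graded pieces, and let $M$ be an $R$-module. A map $F_\infty\to M\otimes\one$ which is null on $F_{a-1}$ lifts to a map of filtrations $F_k\to M\otimes P_{k-a}$.
\end{lema}
\begin{proof}
The obstruction to extending a lift from $F_{k-1}$ to $F_k$ is a composite $\gr_kF\to M\otimes C_{k-a-1}\to M\otimes C_{k-a}$. It is null because its source is induced and the second map is null on fibres.
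\end{proof}

We say that $F$ is \emph{even} if each $\Sigma^{-k}\gr_kF$ is a free $\Lambda$-module on even generators, bounded below and of finite type. The homotopy groups of these modules then form a chain complex $E(F)$ of free $\Lambda_*$-modules. Tensor products over $R$ of even filtrations are even, and $E$ takes them to tensor products over $R_*$. The filtration $R\otimes P$ is even. Since the maps $C_{k-1}\to C_k$ are null on fibres, $E(R\otimes P)$ is a free resolution of $R_*$.

A class $u\in R^{2i}(G)$ with $i>0$ is a map $R\otimes\one\to\Sigma^{2i}R\otimes\one$. It is null on $R\otimes P_0$, and then on $R\otimes P_1$ by parity. By Lemma \ref{lift} it lifts to a map $\tilde u$ which lowers the filtration by two. This defines a class $[u]\in\Ext^2_{\Lambda_*}(R_*,R_*)$, the representative of $u$ in the Rothenberg--Steenrod spectral sequence.

\begin{prop}\label{level}
Let $u_1,\dots,u_d\in R^*(G)$ have positive even degrees, with $d\geq0$, and let $q_1,\dots,q_d\geq1$. Suppose that, for each quotient field $\Bbbk$ of $\Lambda_0$ by a maximal ideal, $\Ext_{\Lambda_*}(R_*,\Bbbk)$ satisfies one of the following:

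\emph{(i)} it vanishes in cohomological degrees $>\ell$;

\emph{(ii)} it is a free module over the polynomial $\Bbbk$-algebra on $[u_1],\dots,[u_d]$, on generators of cohomological degree $\leq\ell+d$.

\noindent Let $M$ be an $R$-module such that each $u_i^{q_i}$ acts on $M\otimes\one$ as a null map of $\Lambda$-modules. Then
$$\cat_M(G)\leq c:=\ell+2\sum_i(q_i-1).$$
\end{prop}
\begin{proof}
We omit even suspensions from the notation. Let $F^i$ be the filtration whose $k$-th term is the fibre of
$$R\otimes P_k\xrightarrow{\ \tilde u_i^{q_i}\ }R\otimes P_{k-2q_i}\longrightarrow R\otimes P_{k-2q_i+1}.$$
This composite is null on graded pieces, so $F^i$ is even. The complex $E(F^i)$ is an extension of $E(R\otimes P)$ by a copy of itself shifted up by $2q_i-1$, with connecting class $\pm[u_i]^{q_i}$. Let $F=F^1\otimes_R\dots\otimes_RF^d$, or $F=R\otimes P$ if $d=0$. Put
$$N=c+d=\ell+\sum_i(2q_i-1).$$

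We first show that $F_N\to F_\infty$ has a section. Compute the cohomology of $\mathrm{Hom}_{\Lambda_*}(E(F),\Bbbk)$ by the $d$ long exact sequences of these extensions. In case (i), the $i$-th sequence raises the top degree by at most $2q_i-1$. In case (ii), the $[u_i]^{q_i}$ form a regular sequence, and the result is $\Ext_{\Lambda_*}(R_*,\Bbbk)/([u_1]^{q_1},\dots,[u_d]^{q_d})$. In both cases the cohomology vanishes above degree $N$.

As this holds for all $\Bbbk$, the complex $E(F)\otimes_{\Lambda_*}\Lambda_0$, which is finitely generated in each bidegree, has projective dimension at most $N$. By the graded Nakayama lemma, $E(F)$ is homotopy equivalent to a complex of projectives concentrated in degrees $\leq N$.

Now let $Y=F_\infty/F_N$. The projection $F_\infty\to Y$ is null on $F_N$. The successive obstructions to making it null on $F_k$, for $k>N$, lie in the groups $H^k\mathrm{Hom}_{\Lambda_*}(E(F),\pi_*Y)=0$. At step $k$ the null-homotopy on $F_{k-2}$ is left unchanged, so the projection is null. This gives the section.

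Next we use $M$. By hypothesis, the fibre sequence
$$\Sigma^{-1}M\otimes\one\longrightarrow M\otimes_RF^i_\infty\xrightarrow{\ \pi_i\ }M\otimes\one$$
splits. Let $\phi_i$ be a retraction of its first map. Since $F^i_0=\Lambda$, the restriction of $\phi_i$ to $M\otimes_RF^i_0$ is given by an $R$-module map $\alpha\colon M\to\Sigma^{-1}M$. Replacing $\phi_i$ by $\phi_i-\alpha\pi_i$, which is still a retraction, we may assume that this restriction is null. By Lemma \ref{lift}, $\phi_i$ lifts to a map of filtrations
$$M\otimes_RF^i_k\to\Sigma^{-1}M\otimes P_{k-1}.$$

Apply these lifts to the $d$ factors of $F$ in turn. Then apply the map of filtrations $M\otimes P^{\otimes d}\to M\otimes P$ given by Lemma \ref{lift} with $a=0$. We obtain a split epimorphism $M\otimes_RF_\infty\to\Sigma^{-d}M\otimes\one$ whose restriction to $M\otimes_RF_N$ factors through $\Sigma^{-d}M\otimes P_{N-d}$. That restriction is again a split epimorphism, by the first part of the proof. Hence $M\otimes P_c\to M\otimes\one$ has a section.
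\end{proof}

We are now in a position to prove the results stated in the introduction. Note that, if $\Bbbk$ has characteristic $p$, base change gives
$$\Ext_{\Lambda_*}(R_*,\Bbbk)=\Ext_{H_*(\Omega G;\F_p)}(\F_p,\Bbbk).$$

\begin{prop}\label{rot}
If $G$ is $\SO(n)$ or $\Spin(n)$ with $n\geq3$, then $\cat_\infty(G)\leq\cupl(G)$.
\end{prop}
\begin{proof}
Take $R=\MU$. Take the integers $q_i$, $i\in I$, of Fact \ref{classical} and the pullbacks to $G$ of the classes $u_i$, $i\in I$, of Lemma \ref{classes}.

We check the hypothesis of Proposition \ref{level}. By Fact \ref{classical}(b), case (i) holds in odd characteristic. In characteristic $2$, the $\Ext$ algebra is the tensor product of $\F_2[z_i:i\in I]$ and an exterior algebra on $\ell$ generators. All these generators lie in $\Ext^1$. The class $z_i$ has total degree $i$, and the exterior generators have total degree $>m$.

Comparing dimensions with Fact \ref{classical}(a), we see that the spectral sequence converging to $H^*(G;\F_2)$ has $E_2=E_\infty$ in total degrees $\leq m$. In this range the elements of filtration at least two are decomposable, so $x_i$ is represented by $z_i$. No differential reaches $\Ext^2$. Hence, by Fact \ref{classical}(c), $[u_i]$ reduces to $z_i^2$, and case (ii) holds.

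Let $c=\cupl(G)$. Consider the linear system over $L$ which expresses that the classes $u_i^{q_i}$, $i\in I$, lie in the ideal $(c_1,\dots,c_{m+1})$ of $\MU^*(B)$. By Theorem \ref{val}, it has a solution in every valuation ring.

Suppose that it has a solution in $L[T]/(\rho)$. The Chern classes of $\xi$ vanish on $G$, so each $u_i^{q_i}$ lies in $(\rho)\cdot\MP[T]^*(G)$. By (\ref{null}), it acts as a null map on $M(T;\rho)\otimes\one$. Then Proposition \ref{level} and Fact \ref{classical}(a) give $M(T;\rho)\in\N_c(G)$. By Lemma \ref{descent}, $\MU\in\N_c(G)$, and Theorem \ref{thick} applies.
\end{proof}

\begin{prop}\label{quot}
Let $\tilde G$ be $\SU(n)$ or $\Sp(n)$, of rank $\ell$, and let $k$ be $n$ or $2n$ respectively. Let $C$ be a central subgroup and $G=\tilde G/C$. Let $q$ be the largest prime power which divides $k$ and is not coprime to $|C|$, with $q=1$ if $C$ is trivial. Then $\cat_\infty(G)\leq c:=\ell+2(q-1)$.
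\end{prop}
\begin{proof}
The ring $H_*(\Omega G;\F_p)$ is polynomial on $\ell$ generators over $\F_p[C]$. So Proposition \ref{level} with $d=0$ shows that $\MU[1/|C|]\in\N_c(G)$.

Let $p$ be a prime dividing $|C|$, and let $q_p\leq q$ be the $p$-part of $k$. The group $C$ acts on the standard representation $\mathbb C^k$ of $\tilde G$ by a faithful character. Let $\eta$ be the associated line bundle on $G$ and let $u=c_1(\eta)$. The representation trivializes $k\eta$, so that $\binom{k}{q_p}u^{q_p}=0$.

Let $s_p$ be the product of $\binom k{q_p}$ and of the primes other than $p$ which divide $|C|$. It is coprime to $p$, and $u^{q_p}=0$ over $R=\MU[1/s_p]$. For the trivial module $\Bbbk=\F_p$, the $\Ext$ algebra is the tensor product of $H^*(C;\F_p)$ and an exterior algebra on $\ell$ generators. The class $[u]$ generates $H^2(C;\F_p)$, so case (ii) holds. For every other $\Bbbk$, case (i) holds. Hence $\MU[1/s_p]\in\N_c(G)$ by Proposition \ref{level}.

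The integers $|C|$ and $s_p$ generate the unit ideal. So $\MU$ is a finite limit of localizations of the spectra just considered, and $\MU\in\N_c(G)$. Apply Theorem \ref{thick}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The cup-length is additive on products and bounds $\cat$ from below, while $\cat_\infty$ is subadditive. So it suffices to show that $\cat_\infty\leq\cupl$ for each factor. For the circle this is clear, and for $\SO(n)$ and $\Spin(n)$ it is Proposition \ref{rot}. The groups $\SU(n)$ and $\Sp(n)$ have cup-length equal to their rank, so Proposition \ref{quot} applies with $C$ trivial.

Finally, let $q$ be the $2$-part of $2n$. By \cite{BB}, $H^*(\PSp(n);\F_2)$ is the tensor product of $\F_2[v]/(v^{2q})$ and an exterior algebra on $n-1$ generators. Its cup-length is $n+2(q-1)$, which is the bound of Proposition \ref{quot}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{typeA}]
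The upper bound is Proposition \ref{quot}. Let $G=\SU(n)/C$ and let $p$ be the prime dividing $q$. By \cite{BB}, the top class of $H^*(G;\F_p)$ is the product of $n-1$ classes of odd degree and of $y^{q-1}$, where $\deg y=2$. The class $y$ vanishes on $\Sigma\Omega G$ by parity, so it has category weight at least two. Category weight is superadditive, does not decrease under pullback, and bounds $\cat$ from below on nonzero classes \cite{Ru}. Applied to the top class of $G^r$, this gives $\cat(G^r)\geq r(n-1+2(q-1))$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{omin}]
By \cite[Fact 4.1 and Cor.~4.10]{Ba}, $\cat(G^r)^{\mathcal R}=\cat(\mathbb L(G)^r)$. By Borel's theorem \cite[Fact 4.3]{Ba}, $\mathbb L(G)$ is homeomorphic to the product of a torus and its commutator subgroup. The result now follows from Theorem \ref{main}.
\end{proof}

\end{document}
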